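\documentclass[11pt]{article}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,microtype}
\usepackage[hidelinks]{hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\F}{\mathbb F_2}
\newcommand{\E}{\mathbb E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\one}{\mathbf 1}

\title{Constant Bit Probes Achieve Polylogarithmic Redundancy\\
for Membership at Dyadic Densities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Storing subsets of size $n/3$ of an $n$-element universe requires linear
redundancy if a membership query may read only a constant number of bits.
For size $n/4$, and for the other dyadic densities, only a logarithmic
lower bound is known. We show that the linear bound fails at these
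densities. For every fixed dyadic $p$, every set of size $pn$ can be stored
in $\log\binom n{pn}+O(\log^2n)$ bits so that each query is answered without
error by $O(1)$ nonadaptive bit probes. If an arbitrarily small constant
fraction of the sets may be omitted, the optimal redundancy is
$\frac12\log n$ up to an additive constant. The same construction samples
a memoryless dyadic source in $\mathsf{NC}^0$ with a seed whose length is
within $O(\log n)$ of the unrestricted optimum. The proof counts competing
memory words in a socket ensemble of fixed degree and controls the count by
inequalities at one output node. This represents a given set for most
shifts of the outputs. A suitable shift for every set is then generated by
a random walk and a linear extractor, inside memory cells that
simultaneously hold other data.
\end{abstract}

\section{Introduction}\label{sec:introduction}
The static membership problem asks for a short encoding of a set
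$S\subseteq[n]$ from which ``is $i\in S$?'' can be answered by reading few
bits~\cite{BMRV02,Pagh01}. For sets of size $pn$, the redundancy is the
number of stored bits in excess of $\log\binom n{pn}$. Viola proved that at
$p=1/3$, a structure with $q$ probes has redundancy at least
$n/2^{O(q)}-\log n$~\cite{ViolaBit}. His argument uses the distance between
$1/3$ and the multiples of $2^{-q}$. It gives nothing when $p$ is
\emph{dyadic}, that is, of the form $a/2^b$. For $p=1/4$ he obtained a lower
bound of $\Omega(\log n)$ by a different method~\cite{ViolaDist}, while all
constant-probe constructions in the literature known to us have redundancy
$\Omega(n)$. We determine which end of this exponential gap is the right
one.

\subsection{Main result}
A decoder with $m$ memory bits and $q$ nonadaptive probes is a map
$F:\{0,1\}^m\to\Sigma_1\times\dots\times\Sigma_n$ in which each output
coordinate depends on at most $q$ input bits. It \emph{represents} a family
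of strings if its image contains that family. As usual in the bit-probe
model, only the memory and the probes are charged. Logarithms are to base
two.

\begin{theorem}\label{thm:main}
For every integer $b\ge1$ there is a constant $q$ with the following
property. Let $n\ge2$, and let $P=P_1\times\dots\times P_n$, where all
masses of the $P_i$ are integer multiples of $2^{-b}$. For every
$\Lambda\ge0$, the family $\{x:P(x)\ge2^{-\Lambda}\}$ is represented by a
decoder with $q$ nonadaptive probes and $\Lambda+O_b(\log^2n)$ bits.

In particular, fix a dyadic $p\in(0,1/2]$ and let $pn$ be an integer. All
subsets of $[n]$ of size at most $pn$ can be stored in
\[
 \log\binom n{pn}+O(\log^2n)
\]
bits with $O(1)$ nonadaptive probes per membership query.
\end{theorem}

Densities above $1/2$ follow by complementation. The decoder is
deterministic and is correct for every set and every query. For statements
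about most inputs we obtain sharper bounds. Let $Q$ denote the upper tail
of the standard normal law.

\begin{theorem}\label{thm:typical}
Fix $\varepsilon\in(0,1)$.
\begin{enumerate}
\item[(a)] Fix a dyadic $p\in(0,1)$ and let $pn$ be an integer. Some
decoder with $O(1)$ nonadaptive probes and
$\log\binom n{pn}+\frac12\log n+O(1)$ bits represents at least a fraction
$1-\varepsilon$ of the sets of size $pn$. For every constant number of
probes, this length is optimal up to the $O(1)$ term.
\item[(b)] Fix a law $P_1$ with finitely many masses, all dyadic. Let $H$
and $\sigma^2>0$ be the mean and variance of $\log(1/P_1(X))$ for
$X\sim P_1$. Some decoder with $O(1)$ nonadaptive probes and
\[
 m=nH+\sigma\sqrt n\,Q^{-1}(\varepsilon)+O(1)
\]
bits maps the uniform law to within total variation distance $\varepsilon$
of $P_1^n$. No map, local or not, does so with more than $O(\log n)$ fewer
bits.
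\end{enumerate}
\end{theorem}

The lower bound in (a) is due to Kane, Ostuni and Wu~\cite{KOW24}. It also
applies to Theorem~\ref{thm:main}, so the optimal worst-case redundancy lies
between $\frac12\log n-O(1)$ and $O(\log^2n)$. We do not close this last
logarithmic factor. The decoders are obtained by the probabilistic method,
and we make no claim about the time needed to encode.

\subsection{Relation to previous results}
Sublinear redundancy has previously required the number of bits read to
grow with $n$. With a constant number of probes to words of
$\Theta(\log n)$ bits, P\u atra\c scu~\cite{Patrascu08} obtained redundancy
$n/\operatorname{polylog}n$. Yu~\cite{Yu20} and Hu, Liang, Yu, Zhang and
Zhou~\cite{HLYZZ25} obtained polylogarithmic redundancy, apart from lookup
tables and hash functions of size $n^{\epsilon}$. The first of these two
results has constant expected query time, and the second has constant
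worst-case query time. They cover all densities. At dyadic densities,
Theorem~\ref{thm:main} replaces the constant number of words by a constant
number of bits.

For random inputs, Mazumdar, Chandar and Wornell~\cite{MCW15} compress a
memoryless source to rate $H+\epsilon$ with
$O(\epsilon^{-1}\log\epsilon^{-1})$ probes. They show that
$\Omega(\log\epsilon^{-1})$ probes are needed for nondyadic sources. The
closest result to ours is that of Horacsek, Lee, Shinkar, Viola and
Zhou~\cite{HLSVZ26}. They sample dyadic product distributions in
$\mathsf{NC}^0$ from $(H+\epsilon)n$ bits for each fixed $\epsilon>0$, using
tools from low-density parity-check codes. In the cell-probe model they
reduce the excess for biased bits to $\sqrt n\operatorname{polylog}n$.
Theorem~\ref{thm:typical}(b) gives the exact second-order term with bit
probes. A sampler may miss atypical strings, so these results do not
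address the guarantee of Theorem~\ref{thm:main}.

Our starting point is Kasai's proof that MacKay--Neal codes of fixed degree
achieve capacity~\cite{Kasai26}. He counts the candidates that compete with
the true word in a socket ensemble with two edge types. An entropy
inequality at one check shows that no linear weight has a positive
exponent. Small supports are excluded separately, by a socket containment
bound. The loss caused by fixing the degree is then only $O(\log N)$ bits.
We follow this scheme, with memory words as the candidates and a query
block in place of a check. His six-bit inequality itself is not used,
because our nodes are nonlinear. Moreover, an ensemble average for each
input is not enough here: one graph must work for exponentially many
inputs.

Several other ideas are borrowed. Montanari and Mossel~\cite{MM08} showed
that nonlinear nodes can overcome Gallager's sparsity bound in the opposite
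problem of smooth encoding. Constraints that forbid every single-variable
flip are the locked constraints of Zdeborov\'a and M\'ezard~\cite{ZM08}.
Our node uses a Maiorana--McFarland function~\cite{McFarland73}. We also use
truncated expansions under bounded independence~\cite{EGLNV98}, the hitting
property of expander walks~\cite{AKS87}, and Trevisan's
extractor~\cite{Trevisan01}. Computing in occupied memory is the idea of
catalytic space~\cite{BCKLS14}, and using other data to absorb the
redundancy of a data structure appears in~\cite{HLYZZ25}. The new parts are
the candidate bound that holds for all inputs at once, and the generation
of shifts in occupied cells with constant locality.

\subsection{Proof outline}
Group the coordinates into blocks of constant size. The decoder applies a
sparse linear map $G$ to the memory $u$, adds a shift $z$, and passes each
block of $Gu+z$ through a fixed node map. The node map turns uniform bits
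into exactly the law of the block. This is the only place where dyadic
masses are needed. A string $x$ then has $2^mP(x)$ preimages on average over
$z$.

Section~\ref{sec:node} gives the two inequalities for one node.
Section~\ref{sec:count} uses them to bound the variance of the number of
preimages, with a single $G$ for all $x$. A constant number of spare bits
therefore suffices to represent any given $x$ for $99\%$ of the shifts.
This proves Theorem~\ref{thm:typical}.

No single shift is thereby guaranteed to work for all $x$. A list of
$O(n)$ random shifts would contain a good one for each $x$, but a query
cannot afford to read the index into that list.
Section~\ref{sec:shifts} instead stores the intermediate values of a
circuit that computes the shift from a short seed. Each stored value is
added to a bit of useful data, so these cells cost no space. The data
disturb the computation, and the circuit is designed so that the
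disturbance only translates the set of bad shifts.

The data must be known before the shift is chosen.
Section~\ref{sec:levels} therefore divides the input into $O(\log n)$ levels
of geometrically decreasing size. The encoding of each level supplies the
data for the next larger one, and each level costs $O(\log n)$ additional
bits.

\section{Ensemble and notation}\label{sec:ensemble}
Write $|u|$ for Hamming weight. The density of a subset of a finite set is
its probability under the uniform law. The binary entropy is $h$ in natural
units and $h_2$ in bits.

We first normalize the source. Coordinates with a deterministic law need no
storage. Group the others into blocks of $2^b$ coordinates, and merge any
remainder into the last block. Every mass of a block is at most
$(1-2^{-b})^{2^b}<1/2$ and is a multiple of $2^{-c}$, where $c=b2^{b+1}$.
From now on, $P_i$ denotes the law of block $i$, restricted to its support.
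The \emph{cost} $\log(1/P_i(x_i))$ of a block lies in $[1,c]$. A block can
always be stored directly in $c$ bits, which settles all cases with a
bounded number of blocks.

\begin{definition}[Socket ensemble with two edge types]\label{def:ensemble}
Fix an integer $d\ge1$ and an even integer $s$, and put
$\Gamma=\F\times\F^s$. Let
\begin{equation}\label{eq:sizes}
 m/d\le N_0\le N\le dm .
\end{equation}
There are $m$ variables and $N$ blocks, each with $s+1$ rows. The first
$N_0$ blocks are \emph{core} blocks, and the others are \emph{optional}.
For edge type 1, every variable has six sockets, and the first row of every
core block has $12d$ sockets. The variable sockets are mapped to the row
sockets by a uniform injection. For edge type 2, every row independently
chooses three independent uniform variables. Adding all edges modulo two
gives a linear map $G:\F^m\to\Gamma^N$ with at most $12d+3$ nonzero entries
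in each row.
\end{definition}

Block $i$ is \emph{silent} for $u$ if the last $s$ coordinates of $(Gu)_i$
vanish. Let $S(u)$ be the set of silent blocks. Only type 2 edges enter
these coordinates. Hence, for fixed $u$ of weight $\beta m$, the blocks are
silent independently with probability
\begin{equation}\label{eq:theta}
 \theta(\beta)=\Bigl(\frac{1+(1-2\beta)^3}{2}\Bigr)^s
 \le\bigl(1-\min\{\beta,1/2\}\bigr)^s .
\end{equation}

\section{Two inequalities at an output node}\label{sec:node}
For a set $A\subseteq\Gamma$ of density $\mu>0$, define
\[
 \rho_A(v)=\mu^{-2}\Pr_{y\in\Gamma}\{y\in A,\ y+v\in A\}.
\]
This compares the probability that two inputs at difference $v$ both lie in
$A$ with its value for independent inputs. It satisfies
$\E_v\rho_A(v)=1$, $\rho_A(0)=1/\mu$ and $0\le\rho_A\le1/\mu$. We need a node
that always notices a change in its first input alone, and that treats any
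change in its other inputs almost as a fresh sample.

\begin{lemma}\label{lem:node}
Let $s\ge2c$ be even, and put $\eta=2^{3c+1-s/2}$. Let $P_i$ be a law whose
masses are positive multiples of $2^{-c}$ and are at most $1/2$. There is a
map $\pi_i$ on $\Gamma$ such that each $A=\pi_i^{-1}(a)$ has density
$P_i(a)$ and satisfies
\begin{equation}\label{eq:node}
 \rho_A(1,0)=0,\qquad
 |\rho_A(\ell,v)-1|\le\eta\quad(\ell\in\F,\ 0\ne v\in\F^s).
\end{equation}
\end{lemma}

The construction is in Appendix~\ref{app:node}. The second inequality
compares the entropy of a support with the probability that one node
detects it.

\begin{lemma}\label{lem:entropy}
Choose $\beta_0\in(0,1/2)$ with $h(\beta_0)\le1/(16d)$. If $s$ is
sufficiently large in terms of $d$, then
\begin{equation}\label{eq:entropy}
 h(\beta)-\frac{1-\theta(\beta)}{4d}\le-\frac1{16ds^2}
 \qquad(s^{-3}\le\beta\le\beta_0).
\end{equation}
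\end{lemma}
\begin{proof}
By \eqref{eq:theta},
$1-\theta(\beta)\ge1-e^{-s\beta}\ge\frac12\min\{1,s\beta\}$. We also have
$h(\beta)\le\min\{1,s\beta\}/(16d)$. For $s\beta\ge1$ this follows from the
choice of $\beta_0$. Otherwise it follows from
$h(\beta)\le\beta\ln(e/\beta)\le\beta(1+3\ln s)$. The left side of
\eqref{eq:entropy} is thus at most $-\min\{1,s\beta\}/(16d)$.
\end{proof}

\section{Candidate counts and typical inputs}\label{sec:count}
A \emph{box} is a product $A=A_1\times\dots\times A_N\subseteq\Gamma^N$ in
which each $A_i$ is a set $\pi_i^{-1}(a)$ from Lemma~\ref{lem:node}. For an
optional block we also allow $A_i=\Gamma$, meaning that the block is not in
use. The number of memory words that produce the box under the shift $z$
is
\[
 Z_A(z)=\#\{u\in\F^m:Gu+z\in A\}.
\]

\subsection{A variance bound for all boxes}
Small sets of rows and of variables are handled by the following lemma,
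which is proved in Appendix~\ref{app:small}.

\begin{lemma}\label{lem:small}
Fix $s$ sufficiently large in terms of $d$. With probability $1-o(1)$ as
$m\to\infty$, uniformly under \eqref{eq:sizes}, both of the following hold.
\begin{enumerate}
\item[(a)] Every set of at most $s^{-3}m$ rows of $G$ is linearly
independent.
\item[(b)] For every $u$ with $1\le|u|\le s^{-3}m$, some core block $i$ has
$(Gu)_i=(1,0)$.
\end{enumerate}
\end{lemma}

In the next proof, we average over the ensemble only quantities that do not
depend on the box. The main term is evaluated for a fixed $G$. This is why
one graph serves all inputs.

\begin{lemma}\label{lem:variance}
Given $c$ and $d$, there are $s$ and $\delta>0$ such that, for all
sufficiently large $m$ and all sizes satisfying \eqref{eq:sizes}, some $G$
in the ensemble has the following properties. Every set of at most
$\delta m$ rows is linearly independent. For every box $A$ of density
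$\mu\ge2^{-m}$ and uniform $z\in\Gamma^N$,
\begin{equation}\label{eq:variance}
 \E_zZ_A=2^m\mu,\qquad
 \frac{\Var_zZ_A}{(\E_zZ_A)^2}\le\frac{2^{-m}}{\mu}+2^{-\delta m}.
\end{equation}
\end{lemma}
\begin{proof}
Put $k=\lfloor s^{-5}m\rfloor$, so that $N/k\le2ds^5$ for large $m$. Choose
$s$ so large that Lemmas~\ref{lem:node}--\ref{lem:small} apply and
\begin{equation}\label{eq:choice}
 \eta\le\tfrac12,\qquad e^{\eta N}\le2^k,\qquad
 \frac{eN}{k}\max\{2^{c+2}\eta,\ 2^c(1-\beta_0)^s,\ 2^{-s}\}\le\tfrac18 .
\end{equation}
This is possible because the three terms in the maximum decay exponentially
in $s$. Write $\mu_i$ for the density of $A_i$ and $\rho_i=\rho_{A_i}$. An
unused block has $\rho_i\equiv1$. The mean in \eqref{eq:variance} is
immediate, and summing over pairs of memory words gives
\begin{equation}\label{eq:second}
 \frac{\E_zZ_A^2}{(\E_zZ_A)^2}=2^{-m}\sum_{u\in\F^m}\Phi(u),
 \qquad \Phi(u)=\prod_{i=1}^N\rho_i((Gu)_i).
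\end{equation}
The term $u=0$ is $2^{-m}/\mu$. We cover the other terms by four classes.
As $\Phi\ge0$, overlaps between the classes do no harm.

\paragraph{Small weights.}
If $1\le|u|\le s^{-3}m$, then $\Phi(u)=0$ by Lemma~\ref{lem:small}(b) and
\eqref{eq:node}.

\paragraph{Weights up to $\beta_0m$.}
Every block has $\mu_i\rho_i\le1$. At a core block that is not silent, this
factor is at most $(1+\eta)/2\le3/4$. Since $\mu\ge2^{-m}$,
\[
 2^{-m}\Phi(u)\le\prod_i\mu_i\rho_i((Gu)_i)
 \le(3/4)^{|[N_0]\setminus S(u)|}.
\]
The right side does not depend on $A$. Its ensemble average, summed over
the words of weight $\beta m$, is exactly
\[
 \binom m{\beta m}\Bigl(1-\frac{1-\theta(\beta)}4\Bigr)^{N_0}
 \le\exp\Bigl\{m\Bigl(h(\beta)-\frac{1-\theta(\beta)}{4d}\Bigr)\Bigr\}.
\]
Apply Lemma~\ref{lem:entropy} and Markov's inequality. With probability
$1-o(1)$, the words with $s^{-3}m<|u|\le\beta_0m$ contribute at most
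$\exp\{-m/(32ds^2)\}$ to \eqref{eq:second}, for every box.

\paragraph{Larger weights with at least $k$ silent blocks.}
For every box, $\Phi(u)\le e^{\eta N}2^{c|S(u)|}\le2^{k+c|S(u)|}$. If
$|u|>\beta_0m$, then \eqref{eq:theta} and \eqref{eq:choice} give
\[
 \E_G\bigl[2^{c|S(u)|}\one\{|S(u)|\ge k\}\bigr]
 \le\sum_{j\ge k}\binom Nj\bigl(2^c(1-\beta_0)^s\bigr)^j\le2\cdot8^{-k}.
\]
By Markov's inequality, with probability $1-o(1)$ these words contribute at
most $2^{-k}$ to \eqref{eq:second}, again for every box.

\paragraph{Words with fewer than $k$ silent blocks.}
Fix $G$ satisfying Lemma~\ref{lem:small} and the two preceding bounds, and
let $u$ be uniform. Since $2k(s+1)\le s^{-3}m$, any $2k$ of the blocks
$(Gu)_i$ are independent and uniform. Put $g_i=\rho_i((Gu)_i)-1$. Then
\[
 \E g_i=0,\qquad \E|g_i|\le\eta+2^{c-s}\le2\eta,\qquad
 \E g_i^2\le\eta^2+2^{2c-s}\le\eta .
\]
Write $g_I=\prod_{i\in I}g_i$. Expand $\prod_i(1+g_i)$ and group the terms
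of degree at least $k$ by their $k$ smallest indices:
\[
 \Phi=T+\sum_{|I|=k}g_I\prod_{i>\max I}(1+g_i),\qquad
 T=\sum_{|I|<k}g_I .
\]
On the event $\mathcal E=\{|S(u)|<k\}$, each product over $i>\max I$ lies
between $0$ and $e^{\eta N}2^{ck}\le2^{(c+1)k}$. Therefore
\[
 \E\bigl[|\Phi-T|\one_{\mathcal E}\bigr]
 \le2^{(c+1)k}\binom Nk(2\eta)^k\le8^{-k}.
\]
The $g_I$ with $|I|<k$ are orthogonal. Hence $\E T=1$ and
$\E T^2\le(1+\eta)^N\le2^k$. Also,
$\Pr(\mathcal E^c)\le\binom Nk2^{-sk}\le8^{-k}$. The Cauchy--Schwarz
inequality gives $|\E[T\one_{\mathcal E^c}]|\le2^{-k}$, and so
\[
 \E[\Phi\one_{\mathcal E}]\le1+2^{-k}+8^{-k}.
\]
Adding the contributions proves \eqref{eq:variance} for a sufficiently
small $\delta\le s^{-3}$.
\end{proof}

Call $z$ \emph{bad} for $A$ if $Z_A(z)=0$, and let $B_A$ be the set of bad
shifts. This set is invariant under translation by $\operatorname{im}G$. By
Chebyshev's inequality,
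\begin{equation}\label{eq:bad}
 \Pr_z\{z\in B_A\}\le2^{-m}/\mu+2^{-\delta m}.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:typical}}
In both parts, $m$ and the number $N$ of blocks are $\Theta(n)$. Take
$N_0=N$, a suitable constant $d$, and $G$ from Lemma~\ref{lem:variance}. For
a fixed shift $z$, the decoder
\[
 F_z(u)=\bigl(\pi_i((Gu)_i+z_i)\bigr)_{i\le N}
\]
uses at most $(s+1)(12d+3)$ probes. A string $x$ corresponds to the box
$\prod_i\pi_i^{-1}(x_i)$, whose density is $P(x)$.

For (a), let $P$ be the $p$-biased product law. Every set of size $pn$ has
$P(x)=2^{-nh_2(p)}$, and Stirling's formula gives
\begin{equation}\label{eq:stirling}
 nh_2(p)=\log\binom n{pn}+\tfrac12\log n+O(1).
\end{equation}
Take $m=\lceil nh_2(p)+\log(2/\varepsilon)\rceil$. By \eqref{eq:bad}, for
large $n$ a uniform shift misses each set with probability at most
$\varepsilon$. Some shift therefore misses at most a fraction $\varepsilon$
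of the sets.

For the converse we use \cite[Thm.~1.2]{KOW24}: for constant locality and
constant density, the output law of a local map on uniform bits is at total
variation distance $1-O(n^{-1/2})$ from the uniform law on the sets of size
$pn$. If a decoder represents a fraction $1-\varepsilon$ of these sets, the
overlap of the two laws is at least
$(1-\varepsilon)\min\{1,2^{-m}\binom n{pn}\}$. Hence
$2^m=\Omega\bigl(\sqrt n\binom n{pn}\bigr)$.

For (b), put $\imath(x)=\log(1/P(x))$, and let $P_z$ be the output law of
$F_z$. The distance between $P$ and $P_z$ is $\sum_x(P(x)-P_z(x))_+$. By
\eqref{eq:variance}, its mean over $z$ is at most
\[
 P\{\imath>m\}+\E_P\bigl[2^{(\imath-m)/2}\one\{\imath\le m\}\bigr]
 +2^{-\delta m/2}.
\]
By the Berry--Esseen theorem, the first term is
$Q((m-nH)/(\sigma\sqrt n))+O(n^{-1/2})$, and every unit interval has
probability $O(n^{-1/2})$ under the law of $\imath$. The second term is
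therefore $O(n^{-1/2})$. A sufficiently large constant in the definition of
$m$ makes the total at most $\varepsilon$. Conversely, any set of $2^m$
strings has $P$-mass at most $P\{\imath\le m+\log n\}+1/n$. If this is at
least $1-\varepsilon$, the same normal approximation gives
$m\ge nH+\sigma\sqrt n\,Q^{-1}(\varepsilon)-\log n-O(1)$. \qed

\section{A good shift for every input}\label{sec:shifts}
This section uses only the following properties of the bad sets. Let
$C\ge1$ and $\delta>0$ be constants, let $M\le Cm$, and let $V$ be a
subspace of $\F^M$. Assume that
\begin{equation}\label{eq:family}
\begin{gathered}
 \text{every nonzero vector of $V^\perp$ has weight greater than
 $\delta m$,}\\
 \text{$\mathcal B$ is a family of at most $2^{Cm}$ $V$-invariant subsets of
 $\F^M$,}\\
 \text{each $B\in\mathcal B$ has density at most $1/100$.}
\end{gathered}
\end{equation}
Throughout, $m$ is sufficiently large in terms of the constants.

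\subsection{Generating shifts from a short input}
We first replace the $M$ uniform bits of a shift by a small power of $m$
uniform bits. The union bound over $\mathcal B$ requires an exponentially
small failure probability. We obtain it by hiding a long random walk in the
values of the generating map.

\begin{lemma}\label{lem:walk}
Assume \eqref{eq:family} and fix an integer $\nu\ge2$. There are
$r=\Theta(m^{1/\nu})$ and a map $g:\F^r\to\F^M$ such that
\[
 \Pr_{y\in\F^r}\{g(y)\in B\}\le\tfrac12\qquad(B\in\mathcal B).
\]
Each coordinate of $g$ is a sum of functions of at most $2\nu$ bits of $y$,
and there are $O(m)$ summands in total.
\end{lemma}
\begin{proof}
Let $K=\lceil(C+1)m\rceil$ and $R=\lceil K^{1/\nu}\rceil$. Write each
$t\in\{0,\dots,K-1\}$ with base-$R$ digits $t_1,\dots,t_\nu$. Let
$\psi(t)\in\F^r$, with $r=\nu(R+1)$, list the bits $\one\{t_l\ge e\}$ for
$1\le l\le\nu$ and $0\le e\le R$. Two of these bits compare $t_l$ with a
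given digit. For each $1\le j<K$, there are thus a set $I_j$ of $2\nu$
positions and a function $\gamma_j$ with
$\gamma_j(\psi(t)|_{I_j})=\one\{t\ge j\}$.

Choose a constant $\lambda$ with $e^{-2\lambda\delta/C}\le1/100$. Let
$z_0\in\F^M$ be uniform. For each $j$ and each $\xi\in\F^{I_j}$, let
$v_{j,\xi}\in\F^M$ have independent coordinates equal to one with
probability $\lambda/M$. All these vectors are independent. Define
\[
 g(y)=z_0+\sum_{j=1}^{K-1}\ \sum_{\xi\in\F^{I_j}}
 \gamma_j(y|_{I_j}+\xi)\,v_{j,\xi}.
\]
Fix $\alpha\in\F^r$ and $B\in\mathcal B$. Condition on all $v_{j,\xi}$ with
$\xi\ne\alpha|_{I_j}$. Then
\[
 g(\alpha+\psi(t))=W_t+o_t,\qquad
 W_t=z_0+\sum_{j\le t}v_{j,\alpha|_{I_j}},
\]
where the vectors $o_t$ are fixed by the conditioning.

Modulo $V$, the sequence $W_t$ is a stationary random walk. Its transition
operator $\mathsf T$ has the eigenvalues $(1-2\lambda/M)^{|w|}$ for
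$w\in V^\perp$. All but the trivial one lie in $[0,1/100]$. Let $\Pi_t$ be
multiplication by the indicator of $B+o_t$ on $L^2(\F^M/V)$. Splitting a
power of $\mathsf T$ into the projection onto the constants and the rest
gives
\[
 \|\Pi_t\mathsf T^{\,t'-t}\Pi_{t'}\|\le\frac1{100}+\frac1{100}
 \qquad(t<t').
\]
The probability that $g(\alpha+\psi(t))\in B$ at $e$ prescribed times is
therefore at most $\frac1{100}50^{-(e-1)}\le50^{-e}$. The probability that
this happens at more than $K/2$ times is at most $2^K50^{-K/2}\le2^{-K}$.

There are at most $2^{r+Cm}$ pairs $(\alpha,B)$, so with probability
$1-o(1)$ it happens for none of them. With probability at least $1/2$, the
total weight of the $v_{j,\xi}$ is at most $2\cdot4^\nu K\lambda=O(m)$. Fix
an outcome with both properties. If $\alpha$ and $t$ are independent and
uniform, then $\alpha+\psi(t)$ is uniform. Averaging over $\alpha$ proves
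the lemma.
\end{proof}

\subsection{Computing in occupied cells}
Storing $y$ directly would cost $r$ bits. We will instead compute it from a
logarithmic seed, using cells of the following kind.

\begin{definition}[Programs on occupied cells]\label{def:program}
A program of locality $q$ has a seed $t$ and cells $w_1,\dots,w_e$. Cell $j$
has a rule $f_j$ that depends on at most $q$ bits of
$(t,w_1,\dots,w_{j-1})$. Given data $a\in\F^e$ and a seed, the cells are
filled in order by
\[
 w_j=a_j+f_j(t,w_1,\dots,w_{j-1}).
\]
The program has $M$ output bits, each depending on at most $q$ bits of
$(t,w)$.
\end{definition}

When $t$ and $w$ are stored, each data bit $a_j=w_j+f_j$ is recovered with
$q+1$ probes. The cells therefore hold $e$ bits of arbitrary data, and only
the seed is redundant. The price is that the data are added to every
intermediate value. This is harmless in the parts of a program that are
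affine for each fixed seed, which is why we need a linear extractor.

\begin{lemma}[\cite{Trevisan01,RRV02}]\label{lem:trevisan}
There is an absolute integer constant $c_0$ with the following property.
For all sufficiently large $r$ and $D=r^3$, there are linear maps
$E_1,\dots,E_J:\F^D\to\F^r$, where $J\le r^{c_0}$ is a power of two, such
that the following holds. If $X$ has min-entropy at least $D/2$ and $j$ is
independent and uniform in $[J]$, then $(j,E_jX)$ is within total variation
distance $1/4$ of uniform.
\end{lemma}

This is Trevisan's extractor, built from a linear code, in the strong form
given by Raz, Reingold and Vadhan. We use one consequence. If
$Y_1,\dots,Y_J\subseteq\F^r$ have density at most $1/2$, then
\begin{equation}\label{eq:disperser}
 \Pr_{\omega\in\F^D}\{E_j\omega\in Y_j\text{ for all }j\}\le2^{-D/2}.
\end{equation}
Otherwise the uniform law on these $\omega$ would have min-entropy at least
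$D/2$, while $(j,E_j\omega)$ would lie in a set of density at most $1/2$.

\begin{lemma}\label{lem:program}
Assume \eqref{eq:family} and fix $\epsilon\in(0,1]$. There is a program
with $O(\log m)$ seed bits, at most $\epsilon m$ cells and locality $O(1)$
such that, for every data vector $a$ and every $B\in\mathcal B$, some seed
gives an output outside $B$.
\end{lemma}
\begin{proof}
The translates of the sets in $\mathcal B$ form a family of at most
$2^{2Cm}$ sets. Apply Lemma~\ref{lem:walk} to this family, with $2C$ in
place of $C$ and with $\nu=c_0+5$, to obtain $g$ and $r$. Take
$D,J,E_1,\dots,E_J$ from Lemma~\ref{lem:trevisan}. Then $JDr=o(m)$. Let $K'$
be a power of two with
\[
 2(C+2)m\le K'D<4(C+2)m,
\]
and let $\omega_1,\dots,\omega_{K'}\in\F^D$ be constants to be chosen below.
The seed is a pair $(t,j)\in[K']\times[J]$. Let $l$ be a large constant. The
program has three stages.

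\paragraph{Selecting a constant.}
For each of the $D$ coordinates, a binary selection tree picks that
coordinate of $\omega_t$. The lowest $l$ levels are merged, so that a leaf
cell reads $l$ seed bits and its rule returns one of $2^l$ built-in
constants. Every other cell reads one seed bit and two children, and its
rule returns the selected child. This stage has at most $2K'D/2^l$ cells.

\paragraph{Applying the extractor.}
Cells with two-input addition rules apply all of $E_1,\dots,E_J$ to the $D$
root cells. Selection trees controlled by $j$ then pick one of the results.
This stage has $O(JDr)=o(m)$ cells. Let $y\in\F^r$ be the contents of its
final cells. For a fixed seed, every rule so far is affine in the earlier
cells, and the vectors $\omega$ enter only as additive constants. Hence
\begin{equation}\label{eq:offset}
 y=E_j\omega_t+o(t,j,a),
\end{equation}
where $o(t,j,a)$ does not depend on $\omega_1,\dots,\omega_{K'}$.

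\paragraph{Expanding to a shift.}
A coordinate of $g(y)$ with at most $l$ summands is computed directly as an
output bit. A longer sum is accumulated along a chain of cells, each adding
at most $l$ summands to its predecessor. The last cell of the chain is the
output bit. A sum of length $L>l$ uses at most $2L/l$ cells, so this stage
has $O(m)/l$ cells. The output is $g(y)+o'(a)$, where each coordinate of
$o'(a)$ is the sum of the data bits along the corresponding chain.

\medskip
For a sufficiently large constant $l$, there are at most $\epsilon m$ cells
in all, and the locality is bounded. It remains to choose the constants.
Take $\omega_1,\dots,\omega_{K'}$ independent and uniform, and fix $a$ and
$B$. By \eqref{eq:offset}, the seed $(t,j)$ gives an output in $B$ exactly
when
\[
 E_j\omega_t\in g^{-1}\bigl(B+o'(a)\bigr)+o(t,j,a).
\]
The set on the right has density at most $1/2$ and does not depend on the
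constants. By \eqref{eq:disperser} and independence over $t$, all seeds fail
with probability at most $2^{-K'D/2}\le2^{-(C+2)m}$. There are at most
$2^{(C+1)m}$ pairs $(a,B)$, so some choice of the constants works for all of
them.
\end{proof}

\section{Division into levels and worst-case representation}\label{sec:levels}
The memory size of a level is fixed in advance, whereas the cost of its
blocks depends on the input. We match the two by moving groups of blocks
between levels. A query needs only the one bit that records the choice for
its own group.

\begin{lemma}\label{lem:groups}
A pool of $L$ blocks can be partitioned into $O_c(\log(L+1))$ groups with
the following property. For all block costs in $[1,c]$ and every
$\tau\in[0,L]$, some union of groups has total cost in $[\tau-c,\tau]$.
\end{lemma}
\begin{proof}
Form the groups in order. If $n_i$ blocks have been placed in the first $i$
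groups, give the next group $\max\{1,\lfloor n_i/c\rfloor\}$ blocks, or all
remaining blocks if there are fewer. Then $n_{i+1}\ge(1+1/(2c))n_i$ except
at the last step, which bounds the number of groups.

Let $\kappa_i$ be the total cost of the first $i$ groups, and let $\Delta$
be the cost of group $i+1$. Since $n_i\le\kappa_i$, we have
$\Delta\le\kappa_i+c$. We show by induction that every
$\tau\in[0,\kappa_i]$ is served by the first $i$ groups. The case $i=0$ is
trivial. Let $\kappa_i<\tau\le\kappa_{i+1}$. If $\tau\ge\Delta$, take group
$i+1$ and apply the hypothesis to $\tau-\Delta$. Otherwise
$\tau<\kappa_i+c$, and we take all of the first $i$ groups. Finally, the
whole pool has cost at least $L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $N$ now be the total number of blocks. If $\Lambda<N$, the family is
empty. If $\Lambda>cN$, store the blocks directly. We may thus assume that
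$N\le\Lambda\le cN$ and that $N$ is large.

\paragraph{Levels.}
Let $m_*$ be a sufficiently large constant. Put
$m_j=\lfloor2^{-j}N/8\rfloor$ for $1\le j\le L$, where $L\le\log N$ is the
last index with $m_j\ge m_*$. Give level $j$ a core of
$\lfloor m_j/(2c)\rfloor$ blocks and a pool of $m_j$ optional blocks, all
disjoint. This uses at most $N/2$ blocks. The remaining blocks form the core
of level $0$, whose optional blocks are those of all the pools. Put
\[
 m_0=\lceil\Lambda\rceil+8-\sum_{j=1}^L(m_j-8-c),
 \qquad\text{so that}\qquad 7N/8\le m_0\le2cN .
\]
Every level satisfies \eqref{eq:sizes} with $d=4c$. Let $G_j$ be the map
that Lemma~\ref{lem:variance} provides for level $j$.

Let $P(x)\ge2^{-\Lambda}$. The core of a level $j\ge1$ costs at most
$m_j/2$. By Lemma~\ref{lem:groups}, we can add groups from its pool so that
the cost of the level lies in $[m_j-8-c,\,m_j-8]$. Assign all other groups
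to level $0$, whose cost is then at most $m_0-8$. Store one selector bit for
each group. Thus $x$ defines at every level $j$ a box $A^{(j)}$ of density
at least $2^{8-m_j}$, with the factor $\Gamma$ at the blocks assigned
elsewhere.

\paragraph{Programs.}
Let $\mathcal B_j$ consist of the bad sets of all level-$j$ boxes of density
at least $2^{8-m_j}$. There are $2^{O(m_j)}$ such boxes. By \eqref{eq:bad},
each bad set has density at most $2^{-8}+2^{-\delta m_j}\le1/100$. The
independence of the rows in Lemma~\ref{lem:variance} gives the first
condition of \eqref{eq:family} for $V=\operatorname{im}G_j$. Hence
\eqref{eq:family} holds with constants that are the same at all levels.

Apply Lemma~\ref{lem:program} with $\epsilon=1/(64c)$. For $j<L$, program
$j$ has at most $\epsilon m_j\le m_{j+1}$ cells. Program $L$ has $O(1)$
cells, since $m_L\le2m_*+1$.

\paragraph{Encoding.}
Process the levels in the order $L,L-1,\dots,0$. The data of program $L$
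are zero. For $j<L$, the data of program $j$ are an initial segment of the
word $u_{j+1}\in\F^{m_{j+1}}$, which has already been chosen. Choose a seed
for which the output $z_j$ of program $j$ is not bad for $A^{(j)}$. Then
choose $u_j\in\F^{m_j}$ with
\[
 G_ju_j+z_j\in A^{(j)}.
\]
The memory consists of the selector bits, the seeds, the cells of all
programs, and those bits of the words $u_j$ that are not used as data. Each
level has $O(\log N)$ seed and selector bits. The total length is
\[
 \sum_{j=0}^Lm_j+O(\log^2N)=\Lambda+O(\log^2N).
\]

\paragraph{Decoding.}
A block $i$ belongs to one of at most two levels, and one selector bit
identifies its level $j$. Its value is
$\pi_i\bigl((G_ju_j)_i+(z_j)_i\bigr)$. The first term involves $O(1)$ bits
of $u_j$. Each of them is either stored directly or recovered from $O(1)$
cells and seed bits of program $j-1$. The second term depends on $O(1)$
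cells and seed bits of program $j$. All of these bits are physically stored,
so the number of probes does not accumulate over the levels. Reading the
bits for both possible levels makes the probes nonadaptive. This proves the
first assertion.

For the membership statement, take the $p$-biased product law. Since
$p\le1/2$, every set of size at most $pn$ has $P(x)\ge2^{-nh_2(p)}$. Put
$\Lambda=nh_2(p)$ and use \eqref{eq:stirling}.
\end{proof}

\section{Conclusion}\label{sec:conclusion}
With a constant number of bit probes, membership at density $1/3$ needs
linear redundancy, while every dyadic density admits redundancy
$O(\log^2n)$. The arithmetic condition in the linear lower bound is
therefore a feature of the problem. The underlying reason is the one found
for MacKay--Neal codes in~\cite{Kasai26}: a node of fixed size can suppress
competing candidates at all weights, so the degree need not grow as the
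redundancy shrinks.

The second logarithmic factor comes from giving each level its own seed and
selectors. It remains open whether $O(\log n)$ redundancy is possible for
all sets, and whether comparable bounds can be attained with an explicit
decoder and a polynomial-time encoder.

\appendix

\section{Construction of the node map}\label{app:node}
\begin{proof}[Proof of Lemma~\ref{lem:node}]
Identify $\F^s$ with $\mathbb K^2$, where $\mathbb K$ is the field with
$2^{s/2}$ elements. Fix an $\F$-linear surjection
$\varphi:\mathbb K\to\F^c$. Put $\tau_0(y_1,y_2)=\varphi(y_1y_2)$. Let
$\tau=\tau_0$ when $y_1\ne0$, and let $\tau(0,y_2)=\varphi(y_2)$. For uniform
$y$, the value $\tau(y)$ is exactly uniform on $\F^c$.

\paragraph{Pairs of inputs.}
Fix $v=(v_1,v_2)\ne0$. A nontrivial character of $\F^{2c}$, evaluated at
$(\tau_0(y),\tau_0(y+v))$, equals $(-1)^{f(y)}$, where
\[
 f(y)=\Tr\bigl(\gamma y_1y_2+\gamma'(y_1+v_1)(y_2+v_2)\bigr),
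 \qquad(\gamma,\gamma')\ne(0,0).
\]
If $\gamma=\gamma'$, then $f$ is affine and nonconstant, so the character
has mean zero. If $\gamma\ne\gamma'$, then $f$ is a nonconstant affine
function of $y_2$ for all but one value of $y_1$. The mean then has absolute
value at most $2^{-s/2}$. By Parseval's identity and the Cauchy--Schwarz
inequality, the pair is within total variation distance $2^{c-1-s/2}$ of
uniform. Replacing $\tau_0$ by $\tau$ changes the pair with probability at
most $2^{1-s/2}$. Hence $(\tau(y),\tau(y+v))$ is within $2^{c+1-s/2}$ of
uniform.

\paragraph{The node.}
Identify $\F^c$, as a set, with $\{0,\dots,2^c-1\}$. Partition this set into
intervals $I_a$ of lengths $2^cP_i(a)$. Define
\[
 \pi_i(\ell,y)=a\quad\Longleftrightarrow\quad
 \bigl(\tau(y)+\ell\,2^{c-1}\bigr)\bmod2^c\in I_a .
\]
For each fixed $\ell$, the output has law $P_i$. An interval of length at
most $2^{c-1}$ cannot contain two points that differ by $2^{c-1}$. Thus
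$\pi_i(0,y)\ne\pi_i(1,y)$, which gives $\rho_A(1,0)=0$.

Let $\mu=P_i(a)$, and consider a difference whose second part is $v\ne0$.
Given the first input bit, the event in the definition of $\rho_A$ says that
$(\tau(y),\tau(y+v))$ lies in a product of two sets of density $\mu$. Its
probability is within $2^{c+1-s/2}$ of $\mu^2$. Dividing by
$\mu^2\ge2^{-2c}$ proves \eqref{eq:node}.
\end{proof}

\section{Small sets of rows and variables}\label{app:small}
\begin{proof}[Proof of Lemma~\ref{lem:small}]
The constants $C_1,C_2,C_3$ below depend only on $d$.

\paragraph{Rows.}
Condition on the type 1 edges and fix $j\le s^{-3}m$ rows. They sum to zero
only if their $3j$ type 2 choices sum to a fixed vector $v$. This requires
$|v|\le3j$. Reveal the choices in order. Call a choice old if it lies in the
support of $v$ or repeats an earlier choice. A choice that is not old must
be repeated later, so at least $3j/2$ choices must be old. Each choice is
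old with conditional probability at most $6j/m$. The expected number of sets
of $j$ rows with zero sum is therefore at most
\[
 \binom{(s+1)N}{j}\,2^{3j}\Bigl(\frac{6j}m\Bigr)^{3j/2}
 \le\Bigl(C_1s\sqrt{j/m}\Bigr)^j .
\]
For large $s$, this is at most $2^{-j}$ throughout the range, and it tends
to zero for each fixed $j$. The sum over $j$ is $o(1)$, which proves (a).

\paragraph{Variables.}
Fix $u$ of weight $w\le s^{-3}m$, and place the $6w$ type 1 sockets of its
support one at a time. At least $12dN_0-6m\ge6m$ row sockets are always
free. A socket therefore lands in a block already hit by this support with
conditional probability at most $12d\cdot6w/(6m)=12dw/m$. The probability of
at least $2w$ such collisions is at most $2^{6w}(12dw/m)^{2w}$.

With fewer collisions, at least $2w$ core blocks are hit exactly once. Such
a block has $(Gu)_i=(1,0)$ unless one of its $3(s+1)$ type 2 choices lies in
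the support of $u$. These exceptions occur independently, each with
probability at most $3(s+1)w/m$. Hence $u$ violates (b) with probability at
most $(C_2sw/m)^{2w}$. The expected number of violating words of weight $w$
is at most
\[
 \binom mw\Bigl(\frac{C_2sw}m\Bigr)^{2w}
 \le\Bigl(\frac{C_3s^2w}m\Bigr)^w .
\]
For large $s$, this too is at most $2^{-w}$ and tends to zero for each fixed
$w$. Summing over $w$ proves (b).
\end{proof}

\section*{Declaration of generative AI use}
The arguments and the text of this manuscript were produced by an AI system.
The proofs have not been refereed or checked by a proof assistant.

\end{document}
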